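\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{known}{Theorem}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cD}{\overline{\mathbb{D}}{}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\title{A counterexample to the corona theorem in the bidisc}
\author{Claude}
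\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the corona theorem fails in the bidisc, and therefore in every polydisc of dimension at least two. The proof consists in finding the minimal majorants in a Bellman-type problem on a non-convex domain.
\end{abstract}

\section{Introduction.}
This paper answers the corona question for the polydisc in the negative. The answer comes from a Bellman-type problem whose minimal solutions can be listed completely. We begin with the terminology and with the results that were available before.

Let $H^\infty(X)$ be the algebra of bounded holomorphic functions on a complex manifold $X$. Functions $f_1,\dots,f_k\in H^\infty(X)$ are called \emph{corona data} if
\begin{equation*}
\inf_{z\in X}\,\max_j|f_j(z)|>0 .
\end{equation*}
One says that \emph{the corona theorem holds for $X$} if, for all corona data, the equation
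\begin{equation}\label{bezout}
f_1g_1+\dots+f_kg_k=1
\end{equation}
has a solution $g_1,\dots,g_k\in H^\infty(X)$. Equivalently, the point evaluations are dense in the maximal ideal space of $H^\infty(X)$. We write $\DD$ for the open unit disc and $\TT$ for the unit circle. Three results frame the problem.

\begin{known}[The disc]
The corona theorem holds for $\DD$.
\end{known}

\begin{known}[Counterexamples]
The corona theorem fails for some Riemann surfaces and for some bounded pseudoconvex domains in $\CC^2$, even with smooth boundary.
\end{known}

\begin{known}[Hardy spaces of the polydisc]
For all corona data on $\DD^n$ and every $p<\infty$, equation~\eqref{bezout} has a solution in the Hardy space $H^p(\DD^n)$.
\end{known}

The first theorem is Carleson's~\cite{Carleson}. In the second, the Riemann surface is due to Cole (see~\cite{Gamelin}), and the domains are due to Sibony~\cite{Sibony75,Sibony87} and to Forn\ae ss and Sibony~\cite{FS}. All these manifolds were designed for the purpose. The third theorem was proved by Li~\cite{Li} and Lin~\cite{Lin}. Treil and Wick~\cite{TW} extended it to matrices with explicit bounds, and~\cite{Xing} is a recent Hardy space result on pseudoconvex domains.

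The case $p=\infty$, $n\geqslant2$ of the third theorem is the corona problem for the polydisc; its history is told in~\cite{book}. Operator reformulations are given in~\cite{Amar,TrentWick}, and a counterexample to an operator-valued analogue in~\cite{AM}. To our knowledge, the problem itself has remained open. We show that the answer is negative already for $n=k=2$ (Theorem~\ref{main}). In particular, the positive answer for polydiscs announced in the preprint~\cite{KR} cannot hold.

Our argument resembles the way in which Dobronravov~\cite{Dob}, building on the theory of Stolyarov and Zatitskiy~\cite{SZ}, finds the sharp constant in the symmetric integral John--Nirenberg inequality. There a function of bounded mean oscillation is viewed as a map all of whose averages lie in a fixed non-convex domain. Rescaled copies of such maps are concatenated along segments contained in the domain. An estimate valid for all the maps at once is encoded in a minimal majorant on the domain, and this majorant is then identified. A similar scheme appears here for corona data, with Poisson averages in place of averages over intervals. What is new in two variables is that a non-constant holomorphic map can be constant on the support of a representing measure. Along such a measure, concatenation can be repeated any number of times without leaving the domain.

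Several ideas are borrowed. Berndtsson and Ransford~\cite{BR} and S\l odkowski~\cite{Slod} treated the corona problem in the disc as a selection problem for a family of convex sets. Gluing holomorphic maps by means of high powers of the variable comes from Poletsky~\cite{Poletsky} and from Bu and Schachermayer~\cite{BS}, and the limit in Subsection~\ref{multiscale} is a multiscale limit as in homogenization theory~\cite{Ng}. The argument of Subsection~\ref{connected} is standard in the theory of Gleason parts, cf.~\cite{Bishop}. As in~\cite{Sibony75}, the final contradiction comes from forced analytic continuation.

\section{The main theorem and its Bellman formulation.}
\begin{theorem}\label{main}
There exist $f_1,f_2\in H^\infty(\DD^2)$ such that
\begin{equation}\label{data}
\tfrac14\leqslant\max\big(|f_1(z)|,|f_2(z)|\big)\leqslant 6,\qquad z\in\DD^2,
\end{equation}
and the equation $f_1g_1+f_2g_2=1$ has no solution $g_1,g_2\in H^\infty(\DD^2)$.
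\end{theorem}

The example can be moved to other domains. Let $\ell^\infty_2$ denote $\CC^2$ with the maximum norm.
\begin{corollary}
The corona theorem fails for the open unit ball of every finite-dimensional complex normed space that contains $\ell_2^\infty$ isometrically. In particular, it fails for $\DD^n$, $n\geqslant2$, and for all bounded symmetric domains of rank at least two.
\end{corollary}
\begin{proof}
By the Hahn--Banach theorem, the isometric embedding $J$ of $\ell_2^\infty$ has a linear left inverse $P$ of norm one. The functions $f_j\circ P$ are corona data on the ball. A bounded solution $g$ for them would give the bounded solution $g\circ J$ for $f_1,f_2$.
\end{proof}

We shall deduce Theorem~\ref{main} from Theorem~\ref{bellman} below, which needs some notation. Normalized Haar measure on any torus is denoted by $m$. The algebra of functions that are continuous on $\cD^2$ and holomorphic in $\DD^2$ is denoted by $A(\DD^2)$. A function $g\in H^\infty(\DD^2)$ has limits $g(\zeta)=\lim_{r\to1}g(r\zeta)$ for almost all $\zeta\in\TT^2$ and is their Poisson integral. These boundary functions are exactly the elements of $L^\infty(\TT^2)$ with spectrum in $\ZZ_+^2$, see~\cite{Rudin}. Let $\Sph$ be the Euclidean unit sphere of $\CC^2$, and put $\ip{\xi}{y}=\operatorname{Re}(\bar\xi_1y_1+\bar\xi_2y_2)$.

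Let $\Omega\subset\CC^d$ be a bounded domain that is star-shaped with respect to every point of an open ball $U$ centered at the origin. Our test maps form the class
\begin{equation*}
\FF=\big\{F\in A(\DD^2)^d\ \big|\ F(\cD^2)\subset\Omega\big\}.
\end{equation*}
Let $B\colon\Omega\times\Sph\to\mathbb{R}$ be bounded and upper semicontinuous. A bounded holomorphic map $g\colon\DD^2\to\CC^2$ is called a \emph{$B$-solution for $F\in\FF$} if, for every $\xi\in\Sph$,
\begin{equation}\label{solution}
\ip{\xi}{g(\zeta)}\leqslant B(F(\zeta),\xi)\quad\text{for almost all }\zeta\in\TT^2 .
\end{equation}
The class of admissible majorants is
\begin{equation*}
\Lambda=\big\{B\ \big|\ B\text{ is bounded and upper semicontinuous, and every }F\in\FF\text{ has a $B$-solution}\big\}.
\end{equation*}
No dependence of the solution on $F$ is prescribed here. Nevertheless, it can always be chosen in the form $g=G\circ F$.

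\begin{theorem}\label{bellman}
A bounded upper semicontinuous function $B$ belongs to $\Lambda$ if and only if there is a holomorphic map $G\colon\Omega\to\CC^2$ such that
\begin{equation}\label{minorant}
\ip{\xi}{G(x)}\leqslant B(x,\xi),\qquad x\in\Omega,\ \xi\in\Sph .
\end{equation}
Thus the minimal elements of $\Lambda$ are exactly the functions $\ip{\xi}{G(x)}$ with $G$ bounded and holomorphic.
\end{theorem}

Sufficiency is clear, since $G\circ F$ is a $B$-solution for $F$. The description of the minimal elements follows from the first assertion. To prove necessity, we lower $B$ while staying in $\Lambda$. Section~\ref{tools} contains two elementary lemmas. In Sections~\ref{concat} and~\ref{graphs} we show that if $F$ equals $x\in U$ on finitely many graphs of automorphisms of the disc, then some solution is constant on their union. In Section~\ref{lowering} we create many such graphs by a change of $F$ that is small in measure. This lowers $B$ near $x$ to a function that is almost linear in $\xi$. Section~\ref{minimal} iterates this step and produces $G$.

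\begin{proof}[Deduction of Theorem~\ref{main} from Theorem~\ref{bellman}]
Take $d=2$ and
\begin{equation*}
\Omega=\big\{|x_1|<4,\ |x_2|<\tfrac12\big\}\cup\big\{|x_1|<\tfrac12,\ |x_2|<4\big\}.
\end{equation*}
This is a union of two convex sets containing $U=\{|x|<\frac12\}$, so it is star-shaped with respect to each point of $U$. Let $F^1,F^2,\dots$ be a sequence in which every element of a countable uniformly dense subset of $\FF$ occurs infinitely often. Lemma~\ref{copies} below, with $\eta=\frac14$, gives a holomorphic map $F^*\colon\DD^2\to\CC^2$ and automorphisms $\phi_k$ of $\DD^2$ with two properties. The values of $F^*$ lie within distance $\frac14$ of $\Omega$, and every $F\in\FF$ is a locally uniform limit of a subsequence of $F^*\circ\phi_k$. The functions $f_j=1-F_j^*$ satisfy~\eqref{data}.

Suppose that $f_1g_1+f_2g_2=1$, where $g=(g_1,g_2)$ is holomorphic and $|g|\leqslant C$. Apply Montel's theorem to the maps $g\circ\phi_k$. We find that for every $F\in\FF$ the equation $(1-F_1)h_1+(1-F_2)h_2=1$ has a holomorphic solution with $|h|\leqslant C$. Put
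\begin{equation*}
L(x)=\big\{y\in\CC^2\ \big|\ |y|\leqslant C,\ (1-x_1)y_1+(1-x_2)y_2=1\big\},\qquad B(x,\xi)=\max_{y\in L(x)}\ip{\xi}{y}.
\end{equation*}
The sets $L(x)$, $x\in\Omega$, are compact and convex. They are non-empty because constant maps belong to $\FF$. The graph of $L$ is closed, so $B$ is upper semicontinuous. Hence $B\in\Lambda$.

Theorem~\ref{bellman} gives a holomorphic map $G$ with $G(x)\in L(x)$ for all $x\in\Omega$. By Cauchy's inequalities on the two bidiscs that form $\Omega$, its Taylor coefficients at the origin satisfy
\begin{equation*}
|G_{jk}|\leqslant C\min\big(4^{-j}2^k,\,2^j4^{-k}\big)\leqslant C\,2^{-(j+k)/2}.
\end{equation*}
So the Taylor series converges for $|x_1|,|x_2|<\sqrt2$, and its sum satisfies $(1-x_1)G_1+(1-x_2)G_2=1$ there. At the point $(1,1)$ this is absurd.
\end{proof}

From now on $\Omega$ and $U$ are as in Theorem~\ref{bellman}, and $D=\diam\Omega$. We fix $C>0$ and consider only majorants with $|B|\leqslant C$. All $B$-solutions then satisfy $|g|\leqslant C$. For $F\in\FF$ and $x\in U$, the union of segments
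\begin{equation*}
Q(F,x)=\big\{x+t(F(z)-x)\ \big|\ t\in[0,1],\ z\in\cD^2\big\}
\end{equation*}
is a compact subset of $\Omega$. In particular,
\begin{equation}\label{star}
x+s(F-x)\in\FF\quad\text{if }s\in A(\DD^2)\text{ and all values of $s$ are sufficiently close to }[0,1].
\end{equation}
The required closeness depends only on $F$ and $x$.

\section{Limits and rescaled copies.}\label{tools}
Automorphisms of $\DD^2$ extend to $\cD^2$ and preserve the null sets of $\TT^2$. If $g$ is a $B$-solution for $F$ and $\phi$ is an automorphism, then $g\circ\phi$ is a $B$-solution for $F\circ\phi$. Solutions also survive passage to the limit.

\begin{lemma}\label{limit}
Every uniformly bounded sequence of holomorphic maps $g_n\colon\DD^2\to\CC^2$ has a subsequence that converges locally uniformly to a map $g$ such that, for each $\xi\in\Sph$,
\begin{equation*}
\ip{\xi}{g}\leqslant\limsup_{n\to\infty}\ip{\xi}{g_n}\quad\text{almost everywhere on }\TT^2 .
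\end{equation*}
If $g_n$ is a $B$-solution for $F_n\in\FF$ and $F_n\to F\in\FF$ in measure on $\TT^2$, then the subsequence can be chosen so that $g$ is a $B$-solution for $F$.
\end{lemma}
\begin{proof}
Take a subsequence that converges weak-$*$ in $L^\infty(\TT^2)$. The Poisson integrals converge locally uniformly. By Fatou's lemma, $\int_E\ip{\xi}{g}\,dm\leqslant\int_E\limsup_n\ip{\xi}{g_n}\,dm$ for every measurable set $E$, which proves the first assertion. For the second, begin by passing to a subsequence along which $F_n\to F$ almost everywhere. Then $\limsup_nB(F_n,\xi)\leqslant B(F,\xi)$ almost everywhere.
\end{proof}

Our cutoff functions are built from
\begin{equation*}
\lambda_\alpha(\zeta)=\Big(\frac{1-\zeta}{2}\Big)^{\alpha},\qquad\zeta\in\cD,\quad 0<\alpha<1 .
\end{equation*}
We have $\lambda_\alpha(1)=0$, $|\lambda_\alpha|\leqslant1$, and $|\arg\lambda_\alpha|\leqslant\pi\alpha/2$. So a product of $k$ values of $\lambda_\alpha$ lies within distance $k\pi\alpha/2$ of $[0,1]$. As $\alpha\to0$, we have $\lambda_\alpha\to1$ uniformly on compact subsets of $\cD\setminus\{1\}$.

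\begin{lemma}\label{copies}
Let $F^1,F^2,\dots$ be a finite or infinite sequence in $\FF$, and let $\eta>0$. There are automorphisms $\phi_k$ of $\DD^2$ and a holomorphic map $F^*\colon\DD^2\to\CC^d$ such that
\begin{enumerate}
\item[(a)] every value of $F^*$ lies within distance $\eta$ of $\bigcup_kQ(F^k,0)$;
\item[(b)] $|F^*(\phi_k(z))-F^k(z)|\leqslant2^{-k}\eta$ whenever $|1-z_1^2|\geqslant2^{-k}\eta$.
\end{enumerate}
If the sequence is finite, then $F^*\in A(\DD^2)^d$, and both properties hold on $\cD^2$.
\end{lemma}
\begin{proof}
Put $\eta_k=2^{-k-2}\eta$ and $H_k(z)=\lambda_{\alpha_k}(z_1^2)F^k(z)$. Choose $\alpha_k$ so small that the values of $H_k$ lie within $\eta_k$ of $Q(F^k,0)$, and that $|H_k-F^k|\leqslant\eta_k$ on the set in~(b). The map $H_k$ vanishes for $z_1=\pm1$. Hence there is a compact set $A_k\subset\cD^2\setminus\{z_1=\pm1\}$ that contains the set in~(b) and outside which $|H_k|\leqslant\eta_k$.

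The automorphisms $z\mapsto\big(\frac{z_1+t}{1+tz_1},z_2\big)$, $0<t<1$, preserve the sets $\{z_1=\pm1\}$. As $t\to1$, they move $A_k$ into any given neighborhood of $\{z_1=1\}$. Choose $\phi_k$ among them inductively, so that $\phi_k(A_k)$ is disjoint from $\phi_j(A_j)$ for $j<k$, and $\sum_{j<k}|H_j\circ\phi_j^{-1}|\leqslant\eta_k$ on $\phi_k(A_k)$. Set
\begin{equation*}
F^*=\sum_jH_j\circ\phi_j^{-1}.
\end{equation*}
At any point, the $j$-th term has norm at most $\eta_j$ for all $j$ with at most one exception. So the series converges pointwise and boundedly, its sum is holomorphic, and~(a) holds. On the set in~(b), the error is at most $2\eta_k+\sum_{j>k}\eta_j\leqslant3\eta_k$.
\end{proof}

\section{Concatenation along a representing measure.}\label{concat}
A probability measure $\mu$ on $\TT^2$ \emph{represents} a point $p\in\DD^2$ if $\int h\,d\mu=h(p)$ for all $h\in A(\DD^2)$.

\begin{proposition}\label{propA}
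Let $B\in\Lambda$, $x\in U$, and $F\in\FF$. Suppose that $\mu$ represents a point $o\in\DD^2$ and that $F=x$ on $\supp\mu$. Then $F$ has a $B$-solution $g$ with the following property: $g(p)=g(o)$ whenever $p\in\DD^2$ is represented by a measure $\mu_p\leqslant c_p\mu$ with $c_p<\infty$.
\end{proposition}

We shall concatenate $n$ copies of $F$ along $\mu$. A bounded solution for the resulting map cannot have large variance on every copy.

After composing with an automorphism, we may assume that $o=0$. Put $H=F-x$. Then $H(0)=\int H\,d\mu=0$, and the Schwarz lemma gives
\begin{equation}\label{schwarz}
|H(w)|\leqslant D\max(|w_1|,|w_2|),\qquad w\in\cD^2 .
\end{equation}

\subsection{The concatenated map.}
Fix $n\geqslant2$. Let $\eta\in(0,1)$ be a small number, to be chosen in~\eqref{eta}. Take a continuous function $\TT^2\to[0,1]$ that equals $1$ where $|H|\leqslant\eta$ and $0$ where $|H|\geqslant2\eta$. A Fej\'er mean of this function of high order is a trigonometric polynomial $\chi$ such that, on $\TT^2$,
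\begin{equation}\label{chi}
0\leqslant\chi\leqslant1,\qquad\chi|H|<3\eta,\qquad\chi\geqslant1-\eta\ \text{ where }|H|\leqslant\eta .
\end{equation}
Regard $\chi$ as a Laurent polynomial, and put $\tau(w)=|w_1w_2|$. There are $L\geqslant1$, $b\in\ZZ_+$, and $\theta\in(0,1)$ such that, for $w\in\cD^2$,
\begin{gather}
|\chi(w)|\leqslant L\,\tau(w)^{-b}\quad\text{if }\tau(w)>0,\label{growth}\\
\dist(\chi(w),[0,1])\leqslant\eta\ \text{ and }\ |\chi(w)H(w)|\leqslant3\eta\quad\text{if }\tau(w)\geqslant\theta .\label{collar}
\end{gather}
For points $w^1,\dots,w^n\in\cD^2$ with non-zero coordinates, define
\begin{equation*}
R_k=\chi(w^1)\cdots\chi(w^{k-1})H(w^k),\qquad\Psi_l=x+R_1+\dots+R_l,\qquad 1\leqslant k,l\leqslant n .
\end{equation*}
We claim that
\begin{equation}\label{range}
\dist(\Psi_l,Q(F,x))\leqslant c_n\sqrt\eta\quad\text{if }\tau(w^j)\geqslant\theta\text{ for all }j<l,
\end{equation}
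where $c_n$ depends only on $n$ and $D$. Indeed, $|\chi(w^j)|\leqslant2$ for $j<l$. If $j<k\leqslant l$, then the product $|R_j||R_k|$ contains the factor $|\chi(w^j)H(w^j)|$, so it is at most $3\cdot4^nD\eta$ by~\eqref{collar}. Hence each of $R_1,\dots,R_l$, except possibly the largest one $R_k$, has norm at most $(3\cdot4^nD\eta)^{1/2}$. The coefficient of $H(w^k)$ in $R_k$ lies within $n2^n\eta$ of $[0,1]$. So $x+R_k$ lies within $n2^nD\eta$ of $Q(F,x)$, and~\eqref{range} follows.

We now fix $\eta$ so that
\begin{equation}\label{eta}
2c_n\sqrt\eta<\dist(Q(F,x),\partial\Omega)\quad\text{and}\quad n(1+D)\eta\leqslant1/n .
\end{equation}
In particular, $\Psi=\Psi_n$ maps $(\TT^2)^n$ continuously into $\Omega$.

For an integer $N>nb$ and $z\in\cD^2$ with $z_1z_2\ne0$, put
\begin{equation*}
\Phi(w)=\big(w_1^{N^2}w_2^N,\,w_1^Nw_2^{N^2}\big),\qquad w^1=z,\qquad w^{k+1}=\Phi(w^k),
\end{equation*}
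\begin{equation*}
W_N(z)=(w^1,\dots,w^n),\qquad F_N=\Psi\circ W_N .
\end{equation*}
The numbers $\tau(w^k)$ do not increase with $k$. For $k\geqslant2$, both coordinates of $w^k$ have modulus at most $\tau(w^{k-1})^N$. Therefore~\eqref{schwarz} and~\eqref{growth} give
\begin{equation}\label{tail}
|R_k|\leqslant DL^n\tau(w^{k-1})^{N-nb},\qquad k\geqslant2 .
\end{equation}
So these terms extend continuously by zero to $\{z_1z_2=0\}$, and $F_N\in A(\DD^2)^d$ by Riemann's removable singularity theorem.

Given $z$, let $l$ be the least index with $\tau(w^l)<\theta$, and let $l=n$ if there is none. Then~\eqref{range} applies to $\Psi_l$, while $|F_N(z)-\Psi_l|\leqslant nDL^n\theta^{N-nb}$ by~\eqref{tail}. In view of~\eqref{eta}, we obtain $F_N\in\FF$ for all large $N$. Let $g_N$ be a $B$-solution for $F_N$.

\subsection{The limit as $N\to\infty$.}\label{multiscale}
Consider the character of $(\TT^2)^n$ with frequency $\beta=(\beta^1,\dots,\beta^n)\ne0$, where $\beta^k\in\ZZ^2$. Let $\beta^l$ be its last non-zero block. The composition of this character with $W_N$ is the character of $\TT^2$ with frequency
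\begin{equation}\label{frequency}
\sum_{k=1}^{l}\begin{pmatrix}N^2&N\\N&N^2\end{pmatrix}^{k-1}\beta^k=N^{2(l-1)}\big(\beta^l+o(1)\big),\qquad N\to\infty .
\end{equation}
This is non-zero for large $N$. Hence the image measures $(W_N)_*m$ converge weak-$*$ to the Haar measure of $(\TT^2)^n$.

Along a subsequence, the vector measures $(W_N)_*(g_Nm)$ also converge weak-$*$. Since $|g_N|\leqslant C$, their limit has a density $\tilde g$ with $|\tilde g|\leqslant C$. The spectrum of $g_N$ lies in $\ZZ_+^2$, so~\eqref{frequency} shows that the Fourier coefficients $\tilde g_\beta$ of $\tilde g$ satisfy
\begin{equation}\label{spectrum}
\tilde g_\beta=0\quad\text{if the last non-zero block of $\beta$ does not belong to }\ZZ_+^2 .
\end{equation}
Let $\xi\in\Sph$, and let $\varphi\geqslant0$ be continuous on $(\TT^2)^n$. The function $\varphi B(\Psi,\xi)$ is bounded and upper semicontinuous, and therefore
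\begin{equation*}
\int\varphi\ip{\xi}{\tilde g}\,dm\leqslant\limsup_{N\to\infty}\int_{\TT^2}\big(\varphi B(\Psi,\xi)\big)\circ W_N\,dm\leqslant\int\varphi B(\Psi,\xi)\,dm .
\end{equation*}
Thus
\begin{equation}\label{constraint}
\ip{\xi}{\tilde g}\leqslant B(\Psi,\xi)\quad\text{almost everywhere on }(\TT^2)^n .
\end{equation}

\subsection{Choice of one copy.}
Let $\kappa$ be a continuous probability density on the group $\TT^2$, supported within distance $1/n$ of the identity. Take its support so small that $\nu=\mu*(\kappa m)$ is supported in $\{|H|\leqslant\eta\}$. The measure $\nu$ has a continuous density. Since $\mu$ represents the origin,
\begin{equation}\label{moments}
\int w^\gamma\,d\nu(w)=0,\qquad\gamma\in\ZZ_+^2\setminus\{0\}.
\end{equation}
For $1\leqslant k\leqslant n$ and almost all $w^k\in\TT^2$, put
\begin{equation*}
h_k(w^k)=\int\tilde g(w^1,\dots,w^n)\prod_{j\ne k}d\nu(w^j).
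\end{equation*}
Then $|h_k|\leqslant C$. We need three more properties of these functions.

First, $h_k$ is the boundary function of a holomorphic map. By Parseval's identity, its Fourier coefficient at $\beta^k$ equals
\begin{equation*}
\sum_{(\beta^j)_{j\ne k}}\tilde g_\beta\prod_{j\ne k}\int w^{\beta^j}d\nu(w).
\end{equation*}
Suppose that $\beta^k\notin\ZZ_+^2$. In each term, let $\beta^l$ be the last non-zero block; then $l\geqslant k$. If $\beta^l\notin\ZZ_+^2$, the term vanishes by~\eqref{spectrum}. Otherwise $l>k$, and the term vanishes by~\eqref{moments}.

Second, $h_k$ is almost a solution for $F$. If $w^j\in\supp\nu$ for all $j\ne k$, then~\eqref{chi} and~\eqref{eta} give
\begin{equation*}
|\Psi-F(w^k)|\leqslant(n-1)\eta+\big(1-(1-\eta)^n\big)D\leqslant1/n .
\end{equation*}
As $\nu$ is absolutely continuous, \eqref{constraint} and Fubini's theorem yield
\begin{equation}\label{almost}
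\ip{\xi}{h_k(w)}\leqslant\sup\big\{B(x',\xi)\ \big|\ x'\in\Omega,\ |x'-F(w)|\leqslant1/n\big\}\quad\text{for almost all }w\in\TT^2 .
\end{equation}

Third, one of the $h_k$ has small variance. Put $y=\int\tilde g\,d\nu^{\otimes n}$. In $L^2(\nu^{\otimes n})$, the function $h_k(w^k)-y$ is the orthogonal projection of $\tilde g$ onto the functions that depend only on $w^k$ and have mean zero. These $n$ subspaces are mutually orthogonal. By Bessel's inequality, one of the functions $h=h_k$ satisfies
\begin{equation*}
\int|h-y|^2\,d\nu\leqslant C^2/n .
\end{equation*}
The average $h^\kappa(z)=\int h(z_1\zeta_1,z_2\zeta_2)\kappa(\zeta)\,dm(\zeta)$ belongs to $A(\DD^2)^2$. If $p$ is represented by $\mu_p\leqslant c_p\mu$, then two applications of Jensen's inequality give
\begin{equation}\label{variance}
|h^\kappa(p)-y|^2\leqslant c_p\int|h^\kappa-y|^2\,d\mu\leqslant c_p\int|h-y|^2\,d\nu\leqslant c_pC^2/n .
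\end{equation}
This includes the point $p=0$, for which $c_p=1$.

Now let $n\to\infty$ and apply Lemma~\ref{limit} to the chosen maps $h$. Their subsequential limit $g$ is a $B$-solution for $F$, by~\eqref{almost} and upper semicontinuity. The supports of the densities $\kappa$ shrink to the identity, so the maps $h^\kappa$ also converge to $g$ in $\DD^2$. By~\eqref{variance}, $g(p)=g(0)$. Proposition~\ref{propA} is proved.

\section{Solutions that are constant on graphs.}\label{graphs}
By a \emph{graph} we mean a set $V=\{(\zeta,\phi(\zeta))\mid\zeta\in\DD\}$, where $\phi$ is an automorphism of $\DD$. Its boundary circle lies in $\TT^2$. Every $p\in V$ is represented by its harmonic measure $\mu_{V,p}$ on this circle. By Harnack's inequality, any two harmonic measures of the same graph are bounded by constant multiples of each other.

\begin{proposition}\label{propB}
Let $B\in\Lambda$, $x\in U$, and $F\in\FF$. If $F=x$ on the graphs $V_1,\dots,V_J$, then $F$ has a $B$-solution that is constant on $V_1\cup\dots\cup V_J$.
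\end{proposition}

\subsection{The case of a connected union.}\label{connected}
Order the graphs so that each $V_j$ with $j\geqslant2$ meets an earlier graph $V_{i(j)}$ at a point $p_j\in\DD^2$. Fix $o\in V_1$ and define
\begin{equation*}
\mu_1=\mu_{V_1,o},\qquad\mu_j=\mu_{j-1}+t_j\big(\mu_{V_j,p_j}-\mu_{V_{i(j)},p_j}\big),
\end{equation*}
where $t_j>0$ is so small that $t_j\mu_{V_{i(j)},p_j}\leqslant\frac12\mu_{j-1}$. The difference in brackets annihilates $A(\DD^2)$. By induction, $\mu_j$ is a probability measure that represents $o$ and dominates a positive multiple of each harmonic measure of $V_1,\dots,V_j$. The last property makes the choice of $t_{j+1}$ possible. By continuity, $F=x$ on $\supp\mu_J$. Proposition~\ref{propA} with $\mu=\mu_J$ gives the required solution.

\subsection{Small graphs.}
Let $c=(a,b)\in\TT^2$ and $\delta\in(0,1)$. In the coordinates
\begin{equation*}
u=\frac{a-z_1}{a+z_1},\qquad v=\frac{b-z_2}{b+z_2},
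\end{equation*}
the bidisc is the product of two right half-planes, and $c$ is the origin. Using the principal square root, define
\begin{equation*}
V_{c,\delta}=\{z\in\DD^2\mid uv=\delta^2\},\qquad\sigma_{c,\delta}(z)=\Big(\frac{2\delta}{\delta+\sqrt u\sqrt v}\Big)^4 .
\end{equation*}
The set $V_{c,\delta}$ is a graph, and $\sigma_{c,\delta}=1$ on it. Taking $u=v=\delta$, we see that
\begin{equation}\label{centre}
(ra,rb)\in V_{c,\delta}\quad\text{for }r=\frac{1-\delta}{1+\delta}.
\end{equation}
Since $\operatorname{Re}(\sqrt u\sqrt v)>0$, we have $|\delta+\sqrt u\sqrt v|^2\geqslant\delta^2+|uv|$. Consequently,
\begin{equation}\label{decay}
|\sigma_{c,\delta}(z)|\leqslant16\Big(1+\frac{|z_1-a|\,|z_2-b|}{4\delta^2}\Big)^{-2}.
\end{equation}
The function $\sigma_{c,\delta}$ extends continuously to the points of $\cD^2$ outside the two faces $\{z_1=a\}$ and $\{z_2=b\}$. Hence its product with any element of $A(\DD^2)$ that vanishes on these faces belongs to $A(\DD^2)$.

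If the closure of a graph $V$ contains $c$, then $V$ meets $V_{c,\delta}$ in $\DD^2$ for all small $\delta$. Indeed, $V$ has an equation $1/v=\beta/u+i\gamma$ with $\beta>0$ and $\gamma\in\mathbb{R}$. The common points are given by
\begin{equation*}
u^2-i\gamma\delta^2u-\beta\delta^2=0,
\end{equation*}
and this equation has a root with positive real part when $\gamma^2\delta^2<4\beta$.

\subsection{The general case.}
Every automorphism of the disc has a fixed point in $\cD$. So two graphs that are disjoint in $\DD^2$ have a common boundary point in $\TT^2$. Choose one such point for each disjoint pair among $V_1,\dots,V_J$, and let $Z$ be the finite set of chosen points. For small $\delta$, the graphs $V_j$ together with the graphs $V_{c,\delta}$, $c\in Z$, have a connected union. Put
\begin{equation*}
\ell_c(z)=\lambda_\alpha(\bar az_1)\lambda_\alpha(\bar bz_2)\quad\text{for }c=(a,b),\qquad s=\prod_{c\in Z}\ell_c\,(1-\sigma_{c,\delta})\in A(\DD^2).
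\end{equation*}
Since $|\ell_c(z)|\leqslant(|z_1-a||z_2-b|)^\alpha$, estimate~\eqref{decay} gives $|\ell_c\sigma_{c,\delta}|\leqslant16(4\delta^2)^\alpha$.

Let $\alpha\to0$ and $\delta\to0$ in such a way that $\delta^\alpha\to0$. Then the values of $s$ approach $[0,1]$ uniformly, and $s\to1$ almost everywhere on $\TT^2$. By~\eqref{star}, the maps $x+s(F-x)$ eventually belong to $\FF$. They equal $x$ on all the old and new graphs. By Subsection~\ref{connected}, they have $B$-solutions that are constant on $V_1\cup\dots\cup V_J$. Lemma~\ref{limit} completes the proof of Proposition~\ref{propB}.

\section{Lowering a majorant.}\label{lowering}
\begin{proposition}\label{propC}
For every $\eps>0$ there is $M\geqslant1$, depending only on $\eps$ and $C$, with the following property. Let $B\in\Lambda$, $|B|\leqslant C$, $x\in U$, and $\rho=\dist(x,\partial\Omega)/(4M)$. Then there is a vector $y$, $|y|\leqslant C$, such that every $F\in\FF$ has a $B$-solution $g$ satisfying
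\begin{equation}\label{flat}
|g-y|\leqslant\eps\quad\text{almost everywhere on }E(F)=\big\{\zeta\in\TT^2\ \big|\ |F(\zeta)-x|<\rho\big\}.
\end{equation}
\end{proposition}

Choose $T\geqslant1$ with $2Ce^{-2T}\leqslant\eps$, and set
\begin{equation*}
M=\exp\Big(32\sum_{k=0}^\infty\Big(1+\frac{k^2}{4T^2}\Big)^{-2}\Big).
\end{equation*}
In the first two subsections, $F$ is fixed, $E=E(F)$, and $y$ is allowed to depend on $F$.

\subsection{Insertion of graphs.}
Fix an integer $q\geqslant2$ and put $\alpha=1/q$. Let $\omega$ run over the $q$-th roots of unity. The compact sets
\begin{equation*}
K_\omega=\big\{(a,\omega a)\ \big|\ a\in\TT,\ |F(a,\omega a)-x|\leqslant\rho\big\}
\end{equation*}
are disjoint and have measure zero in $\TT^2$. Choose disjoint relatively open neighborhoods $O_\omega\subset\cD^2$ of these sets, so that their union $O$ satisfies
\begin{equation}\label{nbhd}
|F-x|<2\rho\ \text{ on }O,\qquad m(O\cap\TT^2)<1/q .
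\end{equation}
There is $\gamma>0$ such that $\max(|z_1-a|,|z_2-b|)\geqslant\gamma$ whenever $(a,b)\in K_\omega$ and $z\in\cD^2\setminus O_\omega$.

Let $N>T$ be a large multiple of $q$, and let $\delta=T/N$. Define
\begin{equation*}
Z_\omega=\{(a,\omega a)\in E\mid a^N=1\},\qquad s_\omega=\prod_{c\in Z_\omega}(1-\sigma_{c,\delta}),
\end{equation*}
\begin{equation*}
\ell(z)=\lambda_\alpha(z_1^N)\lambda_\alpha(z_2^N),\qquad s=\ell\prod_\omega s_\omega .
\end{equation*}
Both coordinates of each $c\in Z_\omega$ are $N$-th roots of unity. So $\ell$ vanishes on the two faces through $c$, and $s\in A(\DD^2)$. The estimates below are made at points where $\ell\ne0$; at all other points $s=\ell=0$.

For $z\in\cD^2$ and $c=(a,b)\in Z_\omega$, put $t_c=N\min(|z_1-a|,|z_2-b|)$. A closed disc of radius $t/N$ contains at most $t+1$ of the $N$-th roots of unity. Also, each coordinate determines the point $c\in Z_\omega$. Hence, for every non-increasing function $\psi\geqslant0$,
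\begin{equation}\label{count}
\sum_{c\in Z_\omega}\psi(t_c)\leqslant2\sum_{k=0}^\infty\psi(k).
\end{equation}
By~\eqref{decay}, $|\sigma_{c,\delta}(z)|\leqslant16(1+t_c^2/(4T^2))^{-2}$. So~\eqref{count} gives $\sum_{c\in Z_\omega}|\sigma_{c,\delta}|\leqslant\log M$, and therefore
\begin{equation}\label{bounded}
|s_\omega|\leqslant M,\qquad|s_\omega-1|\leqslant M\sum_{c\in Z_\omega}|\sigma_{c,\delta}| .
\end{equation}

Now let $z\notin O_\omega$. Put $P=\gamma N/(4T^2)$, and take $N$ so large that $P\geqslant1$. Then~\eqref{decay} gives $|\sigma_{c,\delta}(z)|\leqslant16(1+Pt_c)^{-2}$. Moreover, $|\ell(z)|\leqslant t_c^\alpha$, because $|1-z_1^N|\leqslant N|z_1-a|$ and $|1-z_2^N|\leqslant N|z_2-b|$. Consequently,
\begin{equation*}
|\ell(z)\sigma_{c,\delta}(z)|\leqslant16\,P^{-\alpha}(1+t_c)^{\alpha-2}.
\end{equation*}
Summing over $c$ with the help of~\eqref{count} and~\eqref{bounded}, we find that $\ell(s_\omega-1)\to0$ uniformly outside $O_\omega$ as $N\to\infty$.

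There are only $q$ factors $s_\omega$, and each is bounded by $M$. Hence $s-\ell\to0$ uniformly outside $O$, and $s-\ell s_\omega\to0$ uniformly on $O_\omega$. We fix $N=N(q)$ so large that
\begin{equation}\label{sbounds}
|s|\leqslant2M\ \text{ on }O,\qquad|s-\ell|\leqslant1/q\ \text{ on }\cD^2\setminus O,
\end{equation}
and we put $F_q=x+s(F-x)$.

On $O$, estimates~\eqref{nbhd} and~\eqref{sbounds} give $|F_q-x|<4M\rho=\dist(x,\partial\Omega)$. Outside $O$, the values of $s$ lie within $(\pi+1)/q$ of $[0,1]$, so those of $F_q$ lie within $(\pi+1)D/q$ of $Q(F,x)$. Thus $F_q\in\FF$ for large $q$. The distribution of $\ell$ on $\TT^2$ does not depend on $N$, so $\ell\to1$ in measure as $q\to\infty$. Together with~\eqref{nbhd} and~\eqref{sbounds}, this shows that $F_q\to F$ in measure on $\TT^2$.

\subsection{Estimate on the set $E$.}
We have $F_q=x$ on all the graphs $V_{c,\delta}$ with $c\in\bigcup_\omega Z_\omega$. By Proposition~\ref{propB}, $F_q$ has a $B$-solution $g_q$ that takes a single value $y_q$ on all of them. If there are no such graphs, take any $B$-solution and $y_q=0$. By Lemma~\ref{limit}, along a subsequence $y_q\to y$ and $g_q\to g$ locally uniformly, where $|y|\leqslant C$ and $g$ is a $B$-solution for $F$.

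Let $\omega^q=1$ and $r=(N-T)/(N+T)$. The map $\zeta\mapsto g_q(\zeta,\omega\zeta)-y_q$ is bounded by $2C$ in $\DD$. By~\eqref{centre}, it vanishes at $ra$ whenever $(a,\omega a)\in Z_\omega$. Divide it by the Blaschke product with these zeros, and use the inequality
\begin{equation*}
\log\Big|\frac{\zeta-ra}{1-r\bar a\zeta}\Big|\leqslant-\frac12\Big(1-\Big|\frac{\zeta-ra}{1-r\bar a\zeta}\Big|^2\Big)=-\frac{(1-r^2)(1-|\zeta|^2)}{2|a-r\zeta|^2}.
\end{equation*}
We obtain
\begin{equation}\label{blaschke}
|g_q(\zeta,\omega\zeta)-y_q|\leqslant2C\exp\Big(-\frac{2NT}{(N+T)^2}\sum_{(a,\omega a)\in Z_\omega}\frac{1-|\zeta|^2}{|a-r\zeta|^2}\Big),\qquad\zeta\in\DD .
\end{equation}

Fix any point $(a_0,\omega_0a_0)\in E$. Since $E$ is open, there is an open arc $I\ni a_0$ such that $(a,\omega a)\in E$ for all $a\in I$ and all $\omega\in\TT$ near $\omega_0$. Apply~\eqref{blaschke} with $q$-th roots of unity $\omega_q\to\omega_0$, and keep only the terms with $a\in I$. Since $N(q)\to\infty$, the resulting Riemann sums converge, and
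\begin{equation*}
|g(\zeta,\omega_0\zeta)-y|\leqslant2C\exp\Big(-2T\int_I\frac{1-|\zeta|^2}{|a-\zeta|^2}\,dm(a)\Big).
\end{equation*}
The integral tends to $1$ as $\zeta\to a_0$ radially. So $|g-y|\leqslant2Ce^{-2T}\leqslant\eps$ at every point of $E$ where $g$ has a radial limit. This proves~\eqref{flat} for the given map $F$.

\subsection{One vector for all test maps.}
Let $Y(F)$ be the set of vectors $y$, $|y|\leqslant C$, for which some $B$-solution for $F$ satisfies~\eqref{flat}. We have shown that $Y(F)\ne\varnothing$. Condition~\eqref{flat} means that $\ip{\xi}{g}\leqslant\ip{\xi}{y}+\eps$ almost everywhere on $E(F)$ for each $\xi\in\Sph$. So $Y(F)$ is compact by Lemma~\ref{limit}. It remains to check that any finitely many sets $Y(F^1),\dots,Y(F^J)$ have a common point.

Apply Lemma~\ref{copies} to $F^1,\dots,F^J$ with $\eta=1/n$. We obtain maps $F^*_n$, which belong to $\FF$ for large $n$, and automorphisms $\phi_{k,n}$ such that $F^*_n\circ\phi_{k,n}\to F^k$ almost everywhere on $\TT^2$. Take $y_n\in Y(F^*_n)$ with a corresponding solution $g_n$. We may assume that $y_n\to y$.

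For each $k$, the map $g_n\circ\phi_{k,n}$ is a $B$-solution for $F^*_n\circ\phi_{k,n}$. At almost every point of $E(F^k)$ we eventually have $|F^*_n\circ\phi_{k,n}-x|<\rho$, and hence $|g_n\circ\phi_{k,n}-y_n|\leqslant\eps$. Lemma~\ref{limit} shows that $y\in Y(F^k)$. Proposition~\ref{propC} is proved.

\section{The minimal majorant.}\label{minimal}
We now prove the necessity part of Theorem~\ref{bellman}. Let $B\in\Lambda$ and $|B|\leqslant C$.

\subsection{Construction of $G$ on $U$.}
Let $(x^j,\eps_j)$, $j\geqslant1$, list all pairs formed by a point of a countable dense subset of $U$ and a number $1/k$, $k\in\mathbb{N}$. Put $B_0=B$. Given $B_{j-1}\in\Lambda$, apply Proposition~\ref{propC} to it with $x=x^j$ and $\eps=\eps_j$. This gives $\rho_j$ and $y^j$, and we define
\begin{equation*}
B_j(x,\xi)=
\begin{cases}
\min\big(B_{j-1}(x,\xi),\,\ip{\xi}{y^j}+\eps_j\big),&\text{for }|x-x^j|<\rho_j,\\
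B_{j-1}(x,\xi),&\text{otherwise.}
\end{cases}
\end{equation*}
The function $B_j$ is upper semicontinuous, since the lowering takes place on an open set. Also $|B_j|\leqslant C$, and $B_j\in\Lambda$ by~\eqref{flat}. The decreasing limit $\BB=\lim_jB_j$ is upper semicontinuous. It belongs to $\Lambda$: for $F\in\FF$, apply Lemma~\ref{limit} to a sequence of $B_j$-solutions.

Consider the compact convex sets
\begin{equation*}
K(x)=\big\{y\in\CC^2\ \big|\ \ip{\xi}{y}\leqslant\BB(x,\xi)\text{ for all }\xi\in\Sph\big\},\qquad x\in\Omega .
\end{equation*}
By upper semicontinuity, the graph of $K$ is closed in $\Omega\times\CC^2$, and a countable dense set of vectors $\xi$ suffices in this definition. So a $\BB$-solution for $F$ satisfies $g\in K(F)$ almost everywhere on $\TT^2$. Taking $F$ constant, we see that $K(x)\ne\varnothing$.

For fixed $\eps$, the radius $\rho$ in Proposition~\ref{propC} is a positive continuous function of $x$ and does not depend on the majorant. Hence, for each $k$, the balls $\{|x-x^j|<\rho_j\}$ with $\eps_j=1/k$ cover $U$. On such a ball, all the sets $K(x)$ lie within distance $1/k$ of $y^j$. It follows that
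\begin{equation*}
K(x)=\{G(x)\},\qquad x\in U,
\end{equation*}
where $G\colon U\to\CC^2$ is continuous.

Let $f\colon\cD\to\Omega$ be continuous, and holomorphic in $\DD$. Take a $\BB$-solution for $F(z)=f(z_1)$ and average it over $z_2\in\TT$. By convexity, we get a holomorphic map $h\colon\DD\to\CC^2$ such that
\begin{equation}\label{onevar}
|h|\leqslant C,\qquad h(\zeta)\in K(f(\zeta))\ \text{ for almost all }\zeta\in\TT .
\end{equation}
If $f(\cD)\subset U$, this implies $\int_\TT G(f(\zeta))\,d\zeta=0$. In particular, the integrals of $G$ over all small circles in each coordinate direction vanish. By mollification and Green's formula (Morera's theorem for circles), $G$ is holomorphic in each variable. Being continuous, it is holomorphic in $U$.

\subsection{Extension of $G$ to $\Omega$.}
Fix $x^0\in\Omega$, and put $\Delta=\{t\in\CC\mid\dist(t,[0,1])<\gamma\}$. For small $\gamma>0$ and all $x$ in a small neighborhood $W$ of $x^0$, we have $tx\in\Omega$ for $t\in\overline\Delta$, and $tx\in U$ for $|t|\leqslant2\gamma$. Let $\psi\colon\cD\to\overline\Delta$ be a homeomorphism that is conformal in $\DD$, with $\psi(0)=0$. For $x\in W$, let $h_x$ be given by~\eqref{onevar} with $f(\zeta)=\psi(\zeta)x$.

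The difference $h_x(\zeta)-G(\psi(\zeta)x)$ is bounded and holomorphic in the set $\{\zeta\in\DD\mid|\psi(\zeta)|<2\gamma\}$. This set is connected, because its image under $\psi$ is convex. It contains the origin and a one-sided neighborhood of an arc of $\TT$. The difference has zero boundary values almost everywhere on this arc, so it vanishes identically by the boundary uniqueness theorem.

Thus the Taylor coefficients of $h_x$ at the origin are those of $G(\psi(\zeta)x)$. They are holomorphic functions of $x\in W$, and they are bounded by $C$. Therefore $x\mapsto h_x(\psi^{-1}(1))$ is holomorphic in $W$. Its value at $x$ is the value at $t=1$ of the analytic continuation of the germ $t\mapsto G(tx)$ along $[0,1]$. So it does not depend on the choices made, and we obtain a holomorphic extension of $G$ to $\Omega$, for which we keep the same letter.

By the identity theorem, $h_x(\zeta)=G(\psi(\zeta)x)$ throughout $\DD$. Since the graph of $K$ is closed, \eqref{onevar} gives $G(tx^0)\in K(tx^0)$ for every $t\in\partial\Delta$. Take $t=1+\gamma$ and let $\gamma\to0$. We get $G(x^0)\in K(x^0)$, that is,
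\begin{equation*}
\ip{\xi}{G(x^0)}\leqslant\BB(x^0,\xi)\leqslant B(x^0,\xi),\qquad\xi\in\Sph .
\end{equation*}
This is~\eqref{minorant}. Theorem~\ref{bellman}, and with it Theorem~\ref{main}, is proved.

\end{document}
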